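\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate,hyperref}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{On irreducibility of automorphic Galois representations at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

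\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over a totally real or CM field. We prove that $\rho_{\pi,\lambda}$ is irreducible whenever it satisfies local-global compatibility. There is no condition on $n$, on $\lambda$, on the weight or on self-duality. In particular $\rho_{\pi,\lambda}$ is irreducible for every $\lambda$ in each of the following cases.
\begin{enumerate}[(i)]
\item $\pi$ is potentially unramified at all finite places, for instance of level one.
\item $\pi$ is essentially self-dual over a totally real field, or more generally polarizable.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_F)$, with $F$ totally real or CM. One expects cuspidality to make every member of the associated compatible system $\{\rho_{\pi,\lambda}\}$ irreducible. Over totally real fields this is known for $n=2$ by \cite{Ri77,Ta95} and for $n=3$ by \cite{BR92,BH25}; for $n=4$ see \cite{Sh26}.

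In higher dimension, earlier work mostly concerns polarizable $\pi$ and omits some $\lambda$. Patrikis and Taylor \cite{PT15} obtain a set of primes of positive density. Feng and Whitmore \cite{FW25}, completed by Dai \cite{Da26}, obtain density one if $4\nmid n$ or $n/4$ is prime. Hui \cite{Hu23} obtains all but finitely many $\lambda$ for $n\le6$. Dai \cite{Da25} does so for $n=7,8$ over $\Q$, excluding monodromy $G_2$ and restricting the Hodge--Tate weights for monodromy $\mathrm{Spin}_7$. We prove the following.

\begin{thm}\label{main}
Let $F$ be totally real or CM, let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_F)$, and let $\lambda$ be any finite place of its coefficient field. Suppose that for every finite place $v$ of $F$
\begin{equation}\label{lgc}
\WD(\rho_{\pi,\lambda}|_{\Gal_{F_v}})^{F\text{-}\mathrm{ss}}\cong\rec(\pi_v\otimes|\det|^{(1-n)/2}).
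\end{equation}
Then $\rho_{\pi,\lambda}$ is irreducible.
\end{thm}

By Theorem \ref{known} below, the hypothesis holds for two large classes.

\begin{cor}\label{maincor}
The representation $\rho_{\pi,\lambda}$ is irreducible for every $\lambda$ if either
\begin{enumerate}[(i)]
\item the monodromy operator of $\rec(\pi_v)$ is zero for every finite $v$, or
\item $\pi$ is polarizable.
\end{enumerate}
\end{cor}

Part (i) requires no self-duality. Part (ii) contains the main theorem of \cite{Da25}, without its two conditions and without exceptional $\lambda$. We do not settle the conjecture in full. If $\pi$ is not polarizable and some $\rec(\pi_v)$ has non-zero monodromy, Theorem \ref{main} only reduces it to the equality of the monodromy operators in \eqref{lgc}.

We show that each constituent $U$ of $\rho_{\pi,\lambda}$ is automorphic. To do so we build a family of polarized representations joining an automorphic point to a point of the form $U\chi\oplus\sigma\oplus(U\chi)^*$. If $U$ were not automorphic, the boundary of a unitary Shimura variety would contribute nothing near this second point, and the patched cohomology would be Cohen--Macaulay there. The Galois action on that cohomology has too many weights for this to be possible.

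Several ideas come from elsewhere. Joining components through a point of characteristic $p$ is due to Skinner and Wiles \cite{SW99}. Controlling Selmer groups up to bounded torsion follows \cite{NT23,FKP21}, and patching along an ultrafilter follows \cite{Sc18}. Lemma \ref{twist} is in the spirit of Mazur and Rubin \cite{MR10}. Section 3 adapts the degree shifting of \cite{ACC23,CN23} and the induction on boundary strata of \cite{AHTW26}. The last step is modelled on the fact that modules of covariants of a torus are Cohen--Macaulay only in a bounded range of weights \cite{VdB91}.

Section 2 collects preliminaries. Section 3 produces the automorphic point, Section 4 constructs the family, and Section 5 proves Theorem \ref{main}.

\section{Preliminaries}

Let $p$ be the residue characteristic of $\lambda$ and $\varepsilon$ the cyclotomic character. Coefficients lie in a finite extension $E/\Q_p$, enlarged when necessary, with integers $\cO$, uniformizer $\varpi$ and residue field $k$. A matrix is \emph{regular} if its eigenvalues are distinct.

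A \emph{base change} is a solvable CM extension. One may prescribe its completions at finitely many places and keep it linearly disjoint from the field cut out by $\varepsilon$ and finitely many given $p$-adic representations \cite[Lemma 4.1.2]{CHT08}. We always do so unless we say otherwise.

\subsection{Automorphic Galois representations}

\begin{thm}[\cite{HLTT16,Sc15,Va24}, {\cite[\S1.2]{AHTW26}}, \cite{Ca}]\label{known}
The representation $\rho_{\pi,\lambda}$ is de Rham with distinct Hodge--Tate weights, and \eqref{lgc} holds after semisimplification. If the right side of \eqref{lgc} has zero monodromy, so has the left side. If $\pi$ is polarizable, then \eqref{lgc} holds.
\end{thm}

We call an irreducible representation \emph{automorphic} if it is of the form $\rho_{\pi',\lambda'}$.

\begin{lem}\label{descent}
Let $r$ be a semisimple representation of $\Gal_F$ with distinct Hodge--Tate weights, and $F'/F$ a tower of cyclic CM extensions. If all constituents of $r|_{\Gal_{F'}}$ are automorphic, so are all constituents of $r$. If moreover $r=\rho_{\pi,\lambda}$, then $r$ is irreducible.
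\end{lem}
\begin{proof}
We may assume that $[F':F]$ is prime. A constituent either stays irreducible or is induced from $F'$. Use cyclic descent or automorphic induction accordingly \cite{AC89}. The last assertion is the uniqueness of isobaric decompositions \cite{JS81}.
\end{proof}

Call a local representation (de Rham if $v\mid p$) \emph{generic} if $\Hom(\WD,\WD(1))=0$ over every finite extension. Condition \eqref{lgc} implies this, because $\pi_v$ is generic and essentially unitary. A generic representation is a smooth point of its lifting ring, taken potentially semistable of fixed weights if $v\mid p$; see \cite[Lemma 1.3.2]{BLGGT14} and \cite[Theorem 1.2.7]{Al16}.

For generic $\xi,\xi'$ write $\xi\sim\xi'$ if, over a finite extension, they have lattices on one component of the lifting ring of the trivial representation. As in \cite[\S\S1.3--1.4]{BLGGT14}, this is an equivalence relation, compatible with generic direct sums. It holds between unramified twists, and between generic members of an irreducible rigid analytic family (potentially semistable of fixed weights if $v\mid p$).

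\subsection{Unitary Shimura varieties}\label{shimura}

From now on $F$ is imaginary CM and unramified over $F^+$ at finite places. Put $f=[F^+:\Q]$. We fix a finite set $S$ of places of $F^+$, all split in $F$, containing the places above $p$ and all ramification. We assume that each prime below $S$ or ramified in $F$ splits in an imaginary quadratic subfield. All this can be restored by base change. Let $\Phi$ be a CM type induced from an imaginary quadratic subfield in which $p$ splits. We identify each $v\in S$ with a place of $F$ above it, induced by $\Phi$ if $v\mid p$.

A \emph{polarized} representation of even rank $N$ is a homomorphism from $\Gal_{F^+}$ to the group $\mathcal{G}_N$ of \cite{CHT08}, with multiplier $\varepsilon^{1-N}$. We use the same letter for the underlying representation of $\Gal_F$, and put $W^*=W^{c,\vee}\varepsilon^{1-N}$. At a real place such a homomorphism is just an invertible symmetric matrix.

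Let $X_K$ denote the locally symmetric space of $\GL_b/F$ or of $U(b,b)/F^+$, $b\ge2$, at a neat level. In the second case its complex dimension is $d=b^2f$, and $\partial$ is its Borel--Serre boundary. We use five known facts.

\begin{enumerate}[(A)]
\item \cite{Sc15,NT16}. Modulo a nilpotent ideal of bounded exponent, the Hecke algebras of $X_K$ with $p$-adic or torsion coefficients carry Galois determinants, of dimension $b$ and $2b$ respectively. The cohomology of a stratum of $\partial$ is parabolically induced from that of a Levi subgroup $\prod\GL_{b_i}\times U(b_0,b_0)$, with coefficients in the cohomology of the unipotent radical. Up to Tate twists its determinant is $\bigoplus_i(W_i\oplus W_i^*)\oplus W_0$.

\item \cite[\S2.2]{AHTW26}, after \cite{CS24}. Let $\ell\ne p$ split completely in $F$, with $K$ hyperspecial at $\ell$. Let $\Delta$ be the Hecke operator $\prod_{v\mid\ell}\prod_{i\ne j}(\alpha_{v,i}/\alpha_{v,j}-\ell)$ in the Satake parameters. For $U(b,b)$, a power of $p\Delta$ independent of $K$ kills $H^i$ for $i<d$ and $H^i_c$ for $i>d$, with torsion coefficients. By Hochschild--Serre this holds for all $p$-adic local systems. Hence such a power also kills the torsion in $H^d$ with coefficients in a lattice.

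\item \cite{Sh14,Mo15,BC11,Ca}. A discrete cohomological representation of $U(b,b)$ with $\Delta\ne0$ is cuspidal. Its base change is an isobaric sum of conjugate self-dual cuspidal representations, and it has a polarized Galois representation satisfying \eqref{lgc}. We call these representations \emph{cusp forms}. Conversely, a regular algebraic conjugate self-dual cuspidal representation of $\GL_{2b}$ descends to $U(b,b)$, and also to the definite unitary group if $f$ is even.

\item \cite{We00,Ne18}. Let $R$ be the Galois representation of a cusp form, and $\widetilde F$ the Galois closure of $F$. On the corresponding part of $H^d$, every element of $\Gal_{\widetilde F}$ satisfies its characteristic polynomial on
$$V(R)=\bigotimes_{\tau\in\Phi}\wedge^bR^{\tau},$$
up to a Tate twist. Here the $R^\tau$ are the conjugates of $R$.

\item \cite[Appendix D]{FS21}. Let $v\mid p$ and $m\ge1$. There are arbitrarily small compact open subgroups of $\GL_{2b}(F_v)$ with a lattice in a smooth representation that surjects onto the trivial module $\cO/\varpi^m$ and occurs only in supercuspidal representations.
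\end{enumerate}

\subsection{Patched Galois groups}

Fix a non-principal ultrafilter on the integers $m\ge1$; limits in $m$ are taken along it. An \emph{auxiliary prime} is a sequence $v=(v_m)$ of degree one places of $F$, with $v_m$ split completely in $F(\zeta_{p^m})$. We consider finite sets $Q$ of these. Their residue characteristics are distinct, unramified in $F$ and prime to $S$.

Let $L/F^+$ be a finite Galois extension, unramified outside $S$, that contains $F(\zeta_p)$ and trivializes the residual representations in use. Let $\Gamma_m$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $L$ unramified outside $S$ and $Q_m$. These groups have boundedly many generators. So their quotients by a given term of the Frattini series of the pro-$p$ part are constant along the ultrafilter. Let $\Gamma=\Gamma_Q$ be the inverse limit of these constant values.

Let $\Gamma_F\subset\Gamma$ be the subgroup corresponding to $F$, and $\Gamma'=\Gamma_F\cap\ker\varepsilon$. Each $v\in Q$ gives commuting elements $\phi_v,\iota_v\in\Gamma'$, a Frobenius element and a generator of inertia. By Chebotarev we can add to $Q$ a prime whose Frobenius is any given element of $\Gamma'$; representations are then inflated to the new group. Cohomology of a finite $\Gamma$-module means the limit of Galois cohomology with ramification in $S\cup Q_m$. Poitou--Tate duality passes to this limit, and then to compact, discrete and rational coefficients.

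We shall lift a representation $\varrho$ by multiplying it by elements of $1+\fk$, where $\fk$ is a $\Gamma$-stable module of matrices closed under multiplication. No condition is imposed at real places. A place of $S\cup Q$ is \emph{fixed} if the local representation is prescribed up to conjugation. An auxiliary prime is \emph{free} if $\varrho(\phi_v)$ is arbitrary and
\begin{equation}\label{param}
\varrho(\iota_v)=1+P_v(\varrho(\phi_v))
\end{equation}
for a variable polynomial $P_v$ of degree less than the rank.

Given local lifts across an ideal of square zero, the obstruction to a global lift is a linear form on the dual Selmer group. Suppose we add a free prime with Frobenius $g$. This imposes on a dual class $\psi$ the conditions $\langle\psi(g),P(\varrho(g))\rangle=0$, for all permitted $P$. Dual Selmer groups are Artinian, so finitely many primes suffice to impose these conditions for all $g$ in a given subset of $\Gamma'$.

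\begin{lem}\label{newton}
Let $a$ be a topologically nilpotent scalar that is not a zero divisor on $\fk$, and let $\nu>2h$. Let $\varrho$ be a representation modulo $1+a^\nu\fk$. Suppose it agrees with prescribed exact representations at the fixed places and is unramified at the free primes. Suppose that $a^h$ kills the dual Selmer group of $\fk/a^{h+1}$, or at least carries it into classes on which all obstructions vanish. Then there is an exact representation satisfying the local conditions and congruent to $\varrho$ modulo $1+a^{\nu-h}\fk$.
\end{lem}
\begin{proof}
Let $o$ be the obstruction to lifting $\varrho$ to precision $a^{\nu+h+1}$. The obstruction to lifting $\varrho\bmod a^{\nu-h}$ to precision $a^{\nu+1}$ is $a^ho=0$. Repeat and pass to the limit.
\end{proof}

Call a dual class \emph{cyclotomic} if it has values in scalar matrices and is inflated from $\Gamma/\Gamma'$. Such classes vanish when $p$ is invertible.

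\begin{lem}\label{carayol}
Let $\varrho$ have rank $N$ over a ring $B$, and suppose that the span of $\varrho(\Gamma')$ contains $aM_N(B)$. Let $M$ be a $B$-module and $\psi\in H^1(\Gamma,\ad\varrho\otimes M(1))$. If $\tr(\psi(g)\varrho(g))=0$ for a dense set of $g\in\Gamma'$, then $a^3\psi$ is cyclotomic. The same holds for representations of $\Gamma_F$.
\end{lem}
\begin{proof}
The map $D(g)=\psi(g)\varrho(g)$ extends to a derivation on $B[\Gamma']$ with $\tr D=0$. If $\varrho(y)=0$, then $\tr(D(y)\varrho(g))=\tr D(yg)=0$ for all $g$, so $aD(y)=0$. Thus $aD$ descends to a derivation $D'$ on the span. Put $Z=\sum_iD'(aE_{i1})E_{1i}$. The Leibniz rule gives $aD'(y)=Zy-yZ$. So $a^2\psi$ is inflated from $\Gamma/\Gamma'$. Finally, $a$ times a $\Gamma'$-invariant matrix is scalar.
\end{proof}

\begin{lem}\label{chars}
Assume $\sqrt{-1}\in F$. Let $X$ be the quotient of the maximal abelian pro-$p$ quotient of $\Gamma_F$ by the image of $1+c$ and by inertia at $S$. For $Q$ large enough, $X$ is free over $\Z_p$ and the Frobenius elements at $S$ are part of a basis.
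\end{lem}
\begin{proof}
By class field theory, $X$ is a limit of ray class groups of the norm one torus $T$ of $F/F^+$. It is an extension of a finite class group by $\Z_p^{Q}$, since roots of unity become infinitely divisible at auxiliary primes.

Consider the $y\in T(F^+)$ whose valuations outside $S$ are divisible by $p$. They form finitely many classes modulo $p$-th powers. By Kummer theory, such a $y$ is a $p$-th power in $F(\zeta_{p^\infty})$ only if $y\in\mu(F)T(F^+)^p$. Choose $Q$ so that every other $y$ fails to be a $p$-th power at some prime of $Q$.

A relation $\sum a_v\mathrm{Frob}_v=px$ in $X$ yields such a $y$ that is a $p$-th power at $Q$. So $y\in\mu(F)T(F^+)^p$, and $p$ divides every $a_v$. If all $a_v=0$, it follows that $x\in\Z_p^Q$, hence $x=0$.
\end{proof}

Now let $x$ be a semisimple polarized representation of $\Gamma$ over $E$, generic at $S$, with every $x(\phi_v)$ regular. For a summand $V$ of $\ad x$, let $H^1(V)$ be the Selmer group with the Bloch--Kato condition at $S$ and no condition at $Q$. Let $H^2(V)$ be the dual of the dual Selmer group. For $V=\ad x$ these are the tangent and obstruction spaces. When $H^0(V^\vee(1))=0$, the Greenberg--Wiles formula reads
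\begin{equation}\label{gw}
h^1(V)-h^2(V)=h^0(V)+\sum_{\tau\in\Phi}\dim(V/\mathrm{Fil}^0_\tau)-\sum_{v\mid\infty}\dim V^{c_v}+\sum_{v\in Q}\dim V^{\phi_v}.
\end{equation}
Let $\fz\subset\ad x$ be a $\Gamma$-stable space of matrices that are scalar on each constituent. A class $z\in H^1(\Gamma,\fz)$, trivial at $S$, twists the constituents. It changes the Selmer complex of $V$ to first order by $z\cup\,\cdot:H^1(V)\to H^2(V)$.

\begin{lem}\label{twist}
Let $V_1,\dots,V_s$ be irreducible summands of $\ad x$, stable under $\fz$ and not killed by it. Suppose that the $V_i$ and the $V_i^\vee(1)$ are pairwise non-isomorphic and have no invariants under open subgroups. After adding primes, the map
$$z\mapsto(z\cup\,\cdot)\in\bigoplus_i\Hom(H^1(V_i),H^2(V_i))$$
is surjective on classes trivial at $S$ and at the old primes. The new Frobenius elements may be taken in any dense set of regular elements.
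\end{lem}
\begin{proof}
Otherwise some non-zero tensor $\sum_jb_j\otimes\psi_j$ of Selmer and dual Selmer classes kills the image for every enlargement of $Q$. By duality, $\sum b_j\cup\psi_j$ is then the coboundary of a cochain $\eta$ with values in $\fz^\vee(1)$.

On a class $z$ ramified at new primes $v$, the tensor takes the value $\sum_v\langle z(\iota_v),\eta'(\phi_v)\rangle$. Here $\eta'(g)-\eta(g)$ depends only on the values at $g$ of $x$, the $b_j$ and the $\psi_j$. The only constraint on the $z(\iota_v)$ is orthogonality to $H^1(\Gamma,\fz^\vee(1))$. So $\eta'$ agrees with a cocycle on the regular elements of $\Gamma'$.

Multiply $g$ by a commutator $[g_1,g_2]$ with $g_i\in\ker(x,\varepsilon)$. This changes no cocycle. It changes $\eta'$, up to sign, by
$$\sum_j\bigl(\langle b_j(g_1),\psi_j(g_2)\rangle-\langle b_j(g_2),\psi_j(g_1)\rangle\bigr).$$
The image of $(x,\varepsilon)$ is reductive, so by hypothesis it has no $H^1$ in our modules. Linearly independent classes therefore take independent and arbitrary values on the kernel. So the displayed sum can be made non-zero, a contradiction.
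\end{proof}

\subsection{Patched complexes}\label{complexes}

For $\GL_b$ or $U(b,b)$, fix a weight and a level away from $Q$. At $Q_m$ (and at its conjugates, for $\GL_b$) take the subgroup of the Iwahori subgroup whose diagonal entries map to zero in $\Z/p^m$. In the limit the diamond operators form a power series ring $\Lambda$ over $\cO$.

Let $P=\Lambda[[t_1,\dots,t_\beta]]$. At level $m$, after localizing at a maximal ideal, let the $t_i$ act through the following Hecke operators, each shifted by a constant: lifts of generators of the pseudodeformation ring, the operators of the diagonal torus at $Q_m$, and, for $U(b,b)$, the operator $\Delta$. The cohomology complex is then perfect over the quotient of $P$ in which the diamond operators have order $p^m$.

Take the ultraproduct modulo each power of the maximal ideal of $P$, and then the inverse limit. The result is a bounded complex $C$ of topologically free $P$-modules, possibly of infinite rank. Maps and homotopies pass to this limit. We say that $C$ is \emph{supported} at a point $y:P\to E$ if $C\otimes_{P,y}E$ is not acyclic.

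Fix a finite list of weights and levels for $\GL_b$. Call a representation $W$ of $\Gamma_F$ \emph{absent} if none of the resulting complexes is supported at a point whose determinant and torus characters are those of $W$.

\begin{lem}\label{absent}
An irreducible representation of $\Gal_F$ that is not automorphic is absent for $Q=\emptyset$. Absence is preserved by sufficiently small perturbations. It is also preserved by adding a prime at which, and at whose conjugate, Frobenius is regular.
\end{lem}
\begin{proof}
For $Q=\emptyset$ the support consists of classical eigensystems. Those that are not cuspidal are reducible \cite{Fr98}.

If $C$ is not supported at $y$, some $p^j$ is null-homotopic on $C\otimes_y\cO$. Lift the homotopy to $C$. It gives a null-homotopic endomorphism that is invertible at all points near $y$.

For a new prime, take the patched complex of Iwahori level there. Form its Koszul complex for the old variables at $y$, and invert $p$. Since $q_{v_m}\to1$, the algebra $E[X_1^{\pm1},\dots,X_b^{\pm1}]\rtimes S_b$ acts on the cohomology. The element $\sum_{w\in S_b}w$ factors through hyperspecial level, so it acts as zero. The two-sided ideal that it generates contains a power of $\prod_{i<j}(X_i-X_j)$. So no point with distinct $X_i$ is in the support.
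\end{proof}

\section{A reduction step}

By Lemma \ref{descent} it suffices to show that the constituents of $\rho=\rho_{\pi,\lambda}$ become automorphic after base change. We first make one base change with no disjointness condition, and replace $\pi$ by a cuspidal summand. We may then assume that $\sqrt{-1}\in F$, that $f\ge6n$ is even, and that all constituents of $\rho$ stay irreducible over $F(\zeta_{p^\infty})$. From \eqref{lgc} we retain only that $\rho$ is generic at every finite place.

Fix a constituent $U$, of dimension $n_1$. By class field theory we may assume $n_1\ge2$.

\begin{prop}\label{source}
After base change there are polarized representations $r$ and $r_0=U_0\oplus\sigma_0\oplus U_0^*$ of rank $N>4n_1$, where $U_0$ is a Tate twist of $U$, with the following properties.
\begin{enumerate}[(i)]
\item $r$ is automorphic and irreducible over $F(\zeta_{p^\infty})$. Its monodromy group contains a maximal torus of $\GL_N$.
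\item $r$ and $r_0$ have the same reduction modulo $\varpi$.
\item For $v\in S$ one has $r|_v\sim\xi_v$, where $\xi_v=U|_v\chi_v\oplus\sigma_v\oplus(U|_{v^c}\chi_{v^c})^*$ is generic and $\chi_v,\chi_{v^c}$ are characters.
\item For $\tau\in\Phi$, let $H_1,H_2,H_3$ be the $\tau$-weights of the three summands of $\xi_v$. Then $H_1$ lies entirely above $H_3$ for half of the $\tau$, and entirely below for the other half. Moreover $\sum_\tau e_\tau=0$, where
$$e_\tau=\#\{(s,h)\in H_2\times H_1:s<h\}-\#\{(s,h)\in H_2\times H_3:s<h\}.$$
\end{enumerate}
\end{prop}

Choose a cyclic base change $F_1/F$ of degree at least $4n^2$, split at $S$. Let $T$ consist of two places of $F_1^+$ above each $p$-adic place of $F^+$. Let $\Sigma$ be the set of remaining $p$-adic places.

Call a representation of $\Gal_{F_1}$ \emph{admissible} if it contains a Tate twist of $U$ or $U^*$ and arises from $\rho$ by three operations: Tate twist, passage to a summand, and $W\mapsto W(j)\oplus W(j)^*$ with $j$ large. Admissible representations have distinct weights and are generic everywhere.

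\begin{lem}\label{closure}
For some $b\le n$, an admissible $y$ lies in the Zariski closure of a set of cusp forms on $U(b,b)/F_1^+$ having fixed weight at $T$ and fixed level away from $\Sigma$.
\end{lem}
\begin{proof}
Say that $y$ \emph{occurs} in a sequence of Hecke modules $M_m$ if $y(t_m)\to0$ whenever $t_m$ kills $M_m$. This means that a certain prime of the ultrapower of the Hecke algebra contains the annihilator. So occurrence behaves like support in exact sequences and in spectral sequences of bounded length.

Say that $y$ occurs for a group if it occurs in $H^*(X_{K_m},V\otimes A_m)$. Here $K_m$ is fixed away from $\Sigma$, $V$ is a fixed algebraic lattice at $T$, and $A_m$ is a finite $\cO$-module, not necessarily torsion, with an action of $K_{m,\Sigma}$. By Artin--Rees and Hochschild--Serre, we may shrink $K_{m,\Sigma}$ and take for $A_m$ either $\cO/\varpi^{j_m}$ with $j_m\to\infty$, or any algebraic lattice.

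The representation $\rho$ occurs for $\GL_n$. Let $b$ be minimal such that an admissible representation occurs for $\GL_b$ or $U(b,b)$. By (A), no admissible representation occurs in a boundary stratum of $U(b,b)$ other than the Siegel stratum.

Fix $w_0\in\Sigma$. On $U(b,b)$ we use coefficients $\widetilde V$ whose weight has very rapidly increasing entries at one embedding above $w_0$, and is trivial at the rest of $\Sigma$. Then the central units of every proper Levi subgroup act non-trivially on every Kostant constituent. So $H^*(\partial,\widetilde V)[1/p]=0$; compare \cite[Lemma 4.3.6]{ACC23}. By (B) and (C), it suffices to find an admissible $y$ occurring in $H^d(X_{K_m},\widetilde V)$.

If nothing admissible occurs for $\GL_b$, some admissible $y$ occurs for $U(b,b)$ but not in $\partial$. By (B) it occurs in degree $d$.

Otherwise let an admissible $W$ occur for $\GL_b$. After a large Tate twist, $y=W\oplus W^*$ is admissible, and we may take $V$ to be the invariants of $\widetilde V_T$ under the Siegel unipotent radical $\mathcal N$. Let $q$ be the largest degree in which $W$ occurs, over all $K_m$ and $A_m$. At $W$, cohomology in degree $q$ is right exact in $A_m$. So $W$ occurs in $H^q(X_{K_m},V/\varpi^{j_m})$ for arbitrarily small $K_{m,\Sigma}$.

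We claim that $q\ge f_1-1$, where $f_1=[F_1^+:\Q]$. Central units act by scalars on $V$ and trivially on cohomology. After decreasing $j_m$, they therefore act trivially on $V/\varpi^{j_m}$. So the compact central torus, of dimension $f_1-1$, acts on the space and on the local system. Take principal congruence level at $\Sigma$. Contraction with the $1$-cycles of this torus, and cup product with the $1$-classes pulled back by the determinant, satisfy the Clifford relations up to a bounded power of $p$. The claim follows.

Put $i=d-q$. Since $\dim X_K=d-1$ for $\GL_b$, and $f_1-1\ge3n^2f$, we get
$$0<i\le\dim_{\Q_p}\mathcal N_{\Sigma\setminus\{w_0\}}.$$
Up to bounded torsion, the cohomology of the Siegel stratum has the summand $H^*(X_{K_m},V\otimes\mathcal W)$. Here $\mathcal W$ is the cohomology complex of a lattice in $\mathcal N_\Sigma$ with coefficients in $\widetilde V_\Sigma$. Multiply a primitive invariant vector at $w_0$ by a primitive class of degree $i$ at the other places of $\Sigma$. This class splits off, so there is a map $\mathcal W\to\cO/\varpi^{j_m}[-i]$ that is surjective on $H^i$. The map becomes equivariant after shrinking $K_{m,\Sigma}$.

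By maximality of $q$, the induced map
$$H^{d}(X_{K_m},V\otimes\tau_{\le i}\mathcal W)\to H^q(X_{K_m},V/\varpi^{j_m})$$
is surjective at $W$. It factors through $H^d(X_{K_m},V\otimes\mathcal W)$. Thus $y$ occurs in $H^d$ of the Siegel stratum, and hence in $H^d(\partial,\widetilde V)$. By (B) it occurs in $H^d(X_{K_m},\widetilde V)$ for $U(b,b)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{source}]
We suppress the Tate twists that normalize multipliers. Decompose the base changes of the forms in Lemma \ref{closure} into cuspidal summands. Addition of determinants is a finite map. So a polarized summand $y_0$ of $y$, containing a twist of $U$, lies in the closure of cuspidal summands of one rank $N_0$. The constituents of $y_0$ come in dual pairs, so $N_0$ is even.

Descend these summands to the definite group. Forms on that group are exact in the coefficients. By (E), $y_0$ therefore lies in the closure of forms with the same data away from $\Sigma$ and with two more properties. They are supercuspidal at a place of $\Sigma$, so their Galois representations are irreducible. They also have very large weights in general position at $N_0$ embeddings above $\Sigma$ with distinct restrictions to $F^+$.

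Take a component of this closure through $y_0$, and such a form $\Pi$ on it. Admitting a self-twist by a character of $\Gal(F_1(\zeta_{p^\infty})/F_1)$ is a closed condition, which fails at $y_0$. So we may assume that $\Pi$ is irreducible over $F_1(\zeta_{p^\infty})$. Semistability with bounded weights over a given extension is also a closed condition \cite{Li07,WWE19}. Hence $\Pi|_w\sim y_0|_w$ for all finite $w\notin\Sigma$.

Make a base change of $F$ of degree divisible by $2n_1N_0$. Put $r=\Ind_{F_1}^F(\Pi\theta)$, where $\theta$ is a conjugate self-dual algebraic character with trivial reduction and widely spaced weights. At each $\tau$, the weights of $r$ form $[F_1:F]$ separate blocks of size $N_0$. We may put these blocks in any order. By \cite{AC89}, $r$ is automorphic once it is irreducible.

By Sen's theorem, a maximal torus of the monodromy group contains a conjugate of each Hodge--Tate cocharacter. The $N_0$ special embeddings and their translates under $\Gal(F_1/F)$ give $N=N_0[F_1:F]$ cocharacters. Their determinant is a polynomial in the weights of $\theta$. It is non-zero at $0$, because the special weights dominate all others. Choose the weights of $\theta$ outside the zeros of the finitely many possible polynomials. Then the monodromy group contains a maximal torus, and Mackey's criterion gives the rest of (i).

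The representation $y_0$ extends to $\Gal_F$. Put $r_0=y_0\otimes\Ind_{F_1}^F1$, with its hyperbolic polarization. Its residual characteristic polynomials are those of $r$. These polynomials generate the invariants of $\mathcal G_N$-valued representations \cite{Zu05}. After enlarging $E$, we can conjugate both representations so that their reductions lie in the unique closed orbit with these invariants. This gives (ii).

After a further base change, all ramified places split in $F_1$. Then $r|_v$ is the sum of the $(\Pi\theta)|_w$ for $w\mid v$. Replace $\Pi|_w$ by $y_0|_w$ for $w\notin\Sigma$, and twist the summands by general unramified characters. Call the result $\xi_v$. Take its first summand from one place $w$ and its third from another place $w'$, both in $T$ if $v\mid p$. This gives (iii).

Suppose that at $\tau$ the block of $w$ is $j_\tau$ positions above that of $w'$. Then
$$e_\tau=n_1N_0j_\tau-n_1^2\operatorname{sgn}(j_\tau)+e^0_\tau,$$
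where $|e_\tau^0|\le n_1N_0$ and $e^0_\tau$ is independent of $\theta$. Because of the base change, $\sum e^0_\tau/(n_1N_0)$ is an integer in $[-f,f]$. Take $j_\tau\in\{1,2,3\}$ for half of the $\tau$, and $j_\tau\in\{-1,-2,-3\}$ for the others. Then $\sum j_\tau$ can be any integer in $[-f,f]$. This gives (iv).
\end{proof}

\section{A family of polarized representations}

Properties (i)--(iv) persist under base change. We may assume that, for each $v\in S$, the representations $r|_v$ and $\xi_v$ lie on one geometrically irreducible component $C_v$ of the lifting ring, semistable if $v\mid p$.

Suppose, for a contradiction, that $U$ is not automorphic after any base change. In this section we make further base changes, after which $F$ is fixed. We then fix a level at $S$ for $U(N/2,N/2)$ at which $r$ appears, Iwahori above $p$. The finite list in the definition of absence consists of the weights and levels of $\GL_{n_1}$ that arise from the boundary, untwisted by the $\chi_v$. We enlarge it to account for the automorphism $g\mapsto{}^tg^{-c}$.

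Let $\mathcal X$ be the spectrum of the ring classifying the following data: a polarized lift of $\overline r$ to $\Gamma$, a frame at each $v\in S$ in which the restriction lies on $C_v$, and polynomials $P_v$ satisfying \eqref{param}. At a point of characteristic $0$ where $\phi_v$ is regular, \eqref{param} imposes no condition and determines $P_v$. Put $a=n_1f/2$, so that $a\ge3$.

\begin{prop}\label{family}
For suitable $F$ and $Q$, an irreducible component $Y$ of $\mathcal X$ contains $r$ and a point $x=u_1\oplus\sigma\oplus u_3$, with $u_3=u_1^*$, having the following properties.
\begin{enumerate}[(i)]
\item Every $\phi_v$ is regular at $r$ and at $x$. The point $x$ is generic at $S$, and $\Delta(x)\ne0$. Also $H^2(\ad r)=0$.
\item $u_1=U'\chi$, where $U'$ is absent and the character $\chi$ has local components $\chi_v$.
\item The monodromy group of $x$ is the product of the general linear groups of the three summands. For some $v_0\in Q$, the eigenvalues of $x(\iota_{v_0})$ are multiplicatively independent. For $v\in Q$ and $i=1,3$, no other $n_1$ eigenvalues of $x(\phi_v)$ have the same product as those of $u_i(\phi_v)$.
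\item Grade the summands by $1,0,-1$ or by $-1,0,1$. Then the versal deformation ring of $x$ is
$$E[[z_1,\dots,z_s,\ b_1,\dots,b_a,\ c_1,\dots,c_a,\ w]]/(z_1w),\qquad s=N|Q|-2a+1,$$
where $z,b,c,w$ have degrees $0,2,-2,1$. The branch $z_1=0$ lies in $Y$.
\end{enumerate}
\end{prop}

\subsection{An approximate family}

There is an element $\gamma\in\Gal_F$ that is scalar on each of $r$, $U$ and $U^c$, with $\varepsilon(\gamma)$ of infinite order. Indeed, otherwise $\log\varepsilon$ would factor, on an open subgroup, through the abelianization of the projective monodromy. It would then be a linear combination of logarithms of algebraic characters of weight zero. Summing the Hodge--Tate weights over all embeddings excludes this.

So passing to $\Gamma'$ does not change the identity components of the projective monodromy groups. In particular, the elements regular for $r$ are dense in $\Gamma'$. The elements regular for $U$ and $U^c$ are dense in an open subgroup. All auxiliary primes will be chosen regular for $r$.

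From now on $\varpi$ stays fixed when $E$ is enlarged. Let $e$ be the $\varpi$-adic valuation of $2$. Put $h_0=14+2e$ and $B=\cO[t]/(t^{2h_0+1})$. Write matrices in blocks for $(U_0\oplus U_0^*)\oplus\sigma_0$, and set
$$\mathcal E=\begin{pmatrix}B&tB\\ tB&B\end{pmatrix},\qquad \fk=\begin{pmatrix}t^2B&tB\\ tB&B\end{pmatrix},\qquad\fs=\cO e_1\oplus\cO e_3.$$
Here $e_1,e_2,e_3$ are the projections onto $U_0,\sigma_0,U_0^*$, so that $\fk=\mathcal Ee_2\mathcal E$.

Let $K$ be the group of pairs $(g_1,g_2)$, congruent modulo $\varpi$, with
$$g_1\in1+\varpi tM_N(B)+t^2M_N(B),\qquad g_2\in1+\varpi(\fs+\fk)+t^2M_N(B).$$
Let $K(\nu)=(1+\varpi^\nu tM_N(B))\times(1+\varpi^\nu(\fs+\fk))$. Let $G$ be the semidirect product of $K$ with the image of $(r,r_0,\varepsilon)$. It has two polarized representations over $B$, which we call the \emph{branches}. We take $\nu$ large in terms of $G$ alone.

\begin{lem}\label{embed}
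After base change, $(r,r_0,\varepsilon)$ lifts to a surjection $\Gal_{F^+}\to G/K(\nu)$, unramified outside $S$, with two properties. Its $K$-component is trivial at $S$. At some real place, the $(1,1)$ entry of its symmetric matrix is congruent to a constant plus $t^2$. We may also assume $r_0|_v\equiv\xi_v\equiv1\bmod\varpi^\nu$ for $v\in S$.
\end{lem}
\begin{proof}
Prescribe lifts at the real places, adding $t^2E_{11}$ to one of the symmetric matrices. Filter $K/K(\nu)$ with elementary abelian quotients $M$, and proceed one step at a time.

The obstruction in $H^2(F^+,M)$ vanishes at the real places. After base change it vanishes at all places. One more totally real extension of degree $p$ kills it. Indeed, the everywhere trivial classes in $H^1(M^\vee(1))$ are inflated from a fixed finite group, so their corestrictions are zero; compare \cite[Lemma 2.1]{Qi23}.

Now modify the lift by a class in $H^1(F^+,M)$. We may prescribe this class at the real places and at finitely many completely split primes \cite[(9.2.3)]{NSW08}. This gives the required real behaviour and surjectivity. A last base change removes the new ramification and gives the conditions at $S$.
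\end{proof}

We shall apply Lemma \ref{newton}, with respect to $\varpi$, to three modules: $tM_N(B)$ on the first branch, and $\fs$ and $\fk$ on the second. For the first, the permitted polynomials are the multiples of $t$. For the second, we are lifting a character, and allow any ramification. For the third, they are the multiples of the characteristic polynomial of Frobenius on the upper left block at $t=0$.

\begin{lem}\label{bounded}
There is an $h$, depending only on $G$, with the following property. For each of the three modules, taken modulo $\varpi^{h+1}$, one can add free primes so that $\varpi^h$ kills the dual Selmer group.
\end{lem}
\begin{proof}
Choose finitely many $g_j\in G$ from the part corresponding to $\Gamma'$, regular on both branches at $t=0$. We can arrange that the permitted polynomials in the $g_j$ span the module after inverting $p$. For the first module this follows from the irreducibility of $r$ on $\Gamma'$. For the second it is clear. For the third, the span over all such $g$ contains the lower right block and is stable under bracket with $\fk$, so it is $\fk[1/p]$.

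Let $\Gamma_0$ be the subgroup of $\Gamma'$ that is scalar modulo $\varpi^\nu$ on both branches. Use Frobenius elements from the cosets of $\Gamma_0$ given by the $g_j$. A surviving class, multiplied by a fixed power of $p$, vanishes on $\Gamma_0$.

Multiply a power of $\gamma$ by an element of $K$ to make it scalar on both branches. This gives a central element of $\Gamma/\Gamma_0$. It acts on the dual module by a fixed scalar $\varepsilon_0\ne1$. So $\varepsilon_0-1$ kills $H^1(\Gamma/\Gamma_0,\cdot)$.
\end{proof}

\subsection{The outer summands}

Apply Lemmas \ref{newton} and \ref{bounded} to $\fs$. We get a character $\chi$ of $\Gamma_F$ with local components $\chi_v$, congruent to the approximate one modulo $\varpi^{\nu-h}$.

Next we perturb $U$ without changing it at $S$. All primes are chosen regular for the current $U\chi\oplus(U\chi)^*$. All perturbations are small enough to preserve absence (Lemma \ref{absent}).

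Add $q$ primes. The deformation space of $U$ now has dimension at least $2n_1q-\kappa$, with $\kappa$ independent of $q$. The locus of trivial inertia at the new primes has bounded dimension. So, for large $q$, a component cannot satisfy a multiplicative relation among the inertial eigenvalues at every pair $v,v^c$. At a very general nearby point, the monodromy group of $U\oplus U^c$ therefore contains a maximal torus. Regular elements are then dense in $\Gamma'$.

By Lemma \ref{carayol}, we can now make the deformations of $U$ unobstructed with the old places fixed. Inertia at any further primes then varies freely. Choose these primes so that the Cartan subalgebras of their Frobenius elements span the matrix algebra, both for $U$ and for $U^c$. A second perturbation gives $U'$ such that $u=U'\chi\oplus(U'\chi)^*$ has monodromy $\GL_{n_1}\times\GL_{n_1}$ on $\Gamma'$.

The two off-diagonal summands of $\ad u$ are irreducible. By \eqref{gw} and Proposition \ref{source}(iv), each has
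$$h^1-h^2=\tfrac f2n_1^2-\tfrac f2n_1(n_1-1)=a.$$
By Lemma \ref{twist}, a small change of $\chi$, trivial at $S$, kills their $H^2$. Thus $H^2(\ad u)=0$.

At every prime used so far, $u$ satisfies \eqref{param} with $P_v$ divisible by $\varpi^{\nu-O(1)}$. Here $O(1)$ depends only on $G$. For the primes of Lemma \ref{bounded}, this holds because the $g_j$ are fixed and regular. For the others, it holds because the perturbations are arbitrarily small.

\subsection{The exact family}

Apply Lemmas \ref{newton} and \ref{bounded} to $\fk$, keeping the image in $\mathcal E/\fk$ equal to $u$. At $S$ prescribe $\xi_v$. At an old auxiliary prime, prescribe any lift of Frobenius that is regular at $t=0$, together with the polynomial $P_v$ above. We obtain a representation $\varrho_2$ over $B$ whose value at $t=0$ is $x=u\oplus\sigma$.

Since $\nu$ is large, the monodromy group of $\sigma$ contains $\SL_{N-2n_1}$. So the elements regular for $x$ are dense in $\Gamma'$, and we choose all later primes regular for $x$. The module $tM_N(B)$ similarly gives a lift $\varrho_1$ of $r$ over $B$, constant at $S$. The two lifts agree modulo $\varpi$. Put
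$$A=\{(\alpha_1,\alpha_2)\in\cO[[t]]^2:\alpha_1\equiv\alpha_2\bmod\varpi\}.$$
Then $\varrho=(\varrho_1,\varrho_2)$ is a representation over $A/t^{2h_0+1}$.

\begin{lem}\label{glue}
After adding primes, $\varrho\bmod t^{h_0+1}$ lifts to an $A$-point of $\mathcal X$ that is constant at $S$. Its reduction $\mathfrak p$ to $k[[t]]$ lies on a unique irreducible component $Y$ of $\mathcal X$. This remains true when more primes are added.
\end{lem}
\begin{proof}
Let $\Psi$ be the algebra spanned by $\varrho(\Gamma')$. We claim that $\Psi\supset t^4M_N$. On the first branch it contains $p^{O(1)}M_N$, since $r$ is irreducible on $\Gamma'$. On the second branch it contains an approximation to $\varpi e_2$. It therefore contains $p^{O(1)}$ times an idempotent of $\fk$ close to $e_2$. Multiplying on both sides by approximations to $\varpi\fk$ and using Nakayama's lemma, we find that it contains $p^{O(1)}\fk$. Hence $\Psi\supset p^{O(1)}t^2M_N$. By Lemma \ref{embed}, $t^2M_N\subset\Psi+\varpi^{\nu-O(1)}M_N$. Multiplying this by $t^2$ proves the claim.

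Fix the old places; their local representations lift to $A$ by \eqref{param}. Add free primes. By Lemma \ref{carayol}, $t^{12}$ times any dual Selmer class is cyclotomic.

Let $v$ be the real place of Lemma \ref{embed}. Its symmetric matrix $J$ has the first order variation $JE_{11}J$, whose trace relative to $J$ is $J_{11}$. By duality, a scalar class that becomes trivial at $v$ in $\ad\varrho$ is killed at $v$ by $J_{11}$. It is also killed by $2$, and so by $t^{2e+2}$. All complex conjugations have the same image in $\Gamma/\Gamma'$. Hence $t^{h_0}$ carries the dual Selmer group into cyclotomic classes that are trivial at all real places and all auxiliary primes.

On such a class, the obstruction equals the obstruction to lifting $\det\varrho$ with its given restrictions at $S$. That obstruction vanishes by Lemma \ref{chars}, applied to $\det\varrho/\det r$. So Lemma \ref{newton}, with respect to $t$, gives the $A$-point.

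Now repeat the argument for Artinian deformations of $\mathfrak p$ over $k((t))$, where $t$ is a unit. This time allow arbitrary local lifts on the $C_v$. Their determinants are constant on inertia, so Lemma \ref{chars} still applies. After adding primes, $\mathcal X$ is therefore formally smooth at $\mathfrak p$ over the completed product of the $C_v$; see \cite[\S3.5]{BIP23} for completed local rings at such points. The point $\mathfrak p$ maps to the closed point of this product, which is geometrically irreducible. So only one component passes through $\mathfrak p$.
\end{proof}

The component $Y$ contains both branches. In particular it contains $r$ and $x$. By Lemma \ref{carayol} we may assume $H^2(\ad r)=H^2(\ad\sigma)=0$.

\subsection{Moving the middle summand}

We complete the proof of Proposition \ref{family}. We have
$$\ad x=\ad u\oplus\ad\sigma\oplus V_1\oplus V_3,\qquad V_i=\Ind_F^{F^+}\Hom(\sigma,u_i).$$
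The $V_i$ are irreducible. By \eqref{gw}, $h^1(V_i)-h^2(V_i)=\pm\sum e_\tau=0$.

Let $z$ be coordinates on the smooth versal space of the pair $(u,\sigma)$, and let $w$ range over $H^1(V_1)\oplus H^1(V_3)$. The versal space of $x$ is defined by equations that are odd in $w$:
$$M(z)w+O(w^3)=0.$$
Here $M$ is a square matrix. On the locus where $u$ is fixed, it is block diagonal, with square blocks $M_1$ and $M_3$. By Lemma \ref{twist}, we may assume that $(M_1,M_3)$ is a submersion along the twists of $\sigma$.

On the second branch, $w=tl+O(t^2)$. Both components of $l$ are non-zero, because the span of $\varrho_2(\Gamma')$ contains $p^{O(1)}\fk$. Blow up $w=0$. By submersivity, the strict transform is smooth at $(0,l)$. It contains the second branch, so near this point it is the strict transform of $Y$. Hence $Y$ contains the closure $D$ of the image of the smooth germ
$$\{(z,l'):M(z)l'=0\}\quad\text{at }(0,l).$$

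This germ is smooth over the versal space of $u$. So it has points at which $u$ has become irreducible. Apply Lemma \ref{twist} at such a point. After adding primes, the germ has points where $M$ has corank one. Thus $D$ is a hypersurface in $z$-space passing through $0$.

Intersect $D$ with the locus where $u$ is fixed. The intersection contains a component of $\det M_1\det M_3=0$. At a general point of that component, one block is invertible and the other has corank one. Replace $x$ by such a point.

There is now one variable $w$ and one equation. The equation is $w$ times a function $z_1$ of degree zero, whose derivative along the twists of $\sigma$ is non-zero. Formula \eqref{gw} counts the other variables. The component $Y$ contains the irreducible representation $r$, so it contains the branch $z_1=0$. This proves (iv).

Finally, add to $S$ the places above a prime $\ell$ as in (B). Lemma \ref{carayol} lets us vary the three summands freely at $S$ and at the old primes. Lemma \ref{twist} lets us keep $z_1=0$ while doing so. We choose the new primes needed for this to satisfy the condition on products in (iii). A very general small perturbation then gives (i) and (iii), and it preserves (ii) and (iv). \qed

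\section{Proof}

Let $C_c$, $C$ and $C_\partial$ be the patched complexes of \S\ref{complexes} for the compactly supported, ordinary and boundary cohomology of $U(N/2,N/2)$, in the weight of $r$. They form an exact triangle. The ring $\Lambda$ has $N|Q|$ variables, and $P$ has $\beta$ more.

Let $\fa\subset P$ be the limit of the ideals of functions vanishing on all cusp forms of level $m$. By (B) and (C), after inverting $p\Delta$ we have the following.
\begin{enumerate}[(a)]
\item $C_c$ is a homotopy summand of a complex of flat modules in degrees $\le d$.
\item $C$ is a homotopy summand of its truncation to degrees $\ge d-\beta$.
\item A power of $\fa$ kills the map $C_c\to C$ up to homotopy.
\end{enumerate}
Statement (b) is dual to (a). For (c), the map factors at each level through the image of $H^d_c\to H^d$, up to a fixed power of $p\Delta$.

A point of $P/\fa$ of characteristic $0$ is a semisimple polarized representation of $\Gamma$, together with an ordering of its characters at $Q$. It is semistable at $p$ with the given weights \cite{Li07,WWE19}. By \eqref{gw} and Proposition \ref{family}, the space of these representations has dimension $N|Q|$ near $r$ and near $x$. So $\fa$ has height at least $\beta$ at all points above $r$ and $x$.

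Suppose that $C_\partial$ becomes acyclic after localizing or completing at such a point. Then (a)--(c) and the acyclicity lemma show that $C$ has a single cohomology module there. It lies in degree $d$ and has flat dimension at most $\beta$. Its associated primes have height $\beta$.

\subsection{The boundary}

\begin{lem}\label{boundary}
The complex $C_\partial$ is acyclic after localization at a point above $r$, and after completion at a point above $x$.
\end{lem}
\begin{proof}
By (A), a function vanishing on all reducible determinants is nilpotent on $C_\partial$. This gives the first assertion.

For the second, it suffices to show that no stratum is supported at the point. By (A), such a stratum would have Levi subgroup $\GL_{n_1}\times U(b_0,b_0)$. Its $\GL_{n_1}$ factor would be supported at a point with determinant $u_1$ or $u_3$. Applying $g\mapsto{}^tg^{-c}$, we may assume that it is $u_1$.

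By the geometric lemma, the torus characters of that point at $v$ and $v^c$, for $v\in Q$, are taken from those of $x$. Their products are components of the central character. By class field theory, this character corresponds to $\det u_1$. By Proposition \ref{family}(iii), the torus characters are therefore those of $u_1$.

Up to bounded torsion, the coefficients on this factor are algebraic lattices. Cup product with $\chi^{-1}\circ\det$ now shows that $U'$ is not absent, a contradiction.
\end{proof}

\begin{lem}\label{nonzero}
At some point above $x$, let $H$ be the cohomology of the completion of $C$. Then the annihilator of $H$ vanishes on the branch $z_1=0$.
\end{lem}
\begin{proof}
By (C), the complex $C$ is supported at a point above $r$. Only one component of the space of representations passes through that point. It is finite over the closure of the image of $Y$, so it contains a point above $x$. Let $\eta$ be its generic point. By Lemma \ref{boundary}, $\eta$ is an associated prime of the cohomology localized at $r$. Hence $H^{d-\beta}(C\otimes\kappa(\eta))\ne0$.

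Choose a discrete valuation ring $\mathcal V\subset\kappa(\eta)$ centred at the point above $x$. By (b), $H^{d-\beta}(C\otimes\mathcal V)$ embeds in $C^{d-\beta}\otimes\mathcal V$. This module is torsion-free and separated, since it embeds in a product of copies of $\mathcal V$. So a non-zero class remains non-torsion after completion. A function killing $H$ must therefore vanish in $\widehat{\mathcal V}$. The generic point of $\widehat{\mathcal V}$ is an irreducible representation, and we may choose $\mathcal V$ divisorial, so that this point is the generic point of the branch $z_1=0$.
\end{proof}

\subsection{The Galois action}

Choose conjugates $g_1=\iota_{v_0},g_2,\dots,g_s$ of $\iota_{v_0}$ in $\Gamma_F$ with two properties. Their images under $x$ generate a dense subgroup of the monodromy group. They also detect all off-diagonal classes in $H^1(\Gamma_F,\ad x)$. This is possible by Proposition \ref{family}(iii) and inflation-restriction.

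The prime $v_0$ has degree one, and no other auxiliary prime has its residue characteristic. So, for each $\tau\in\Phi$, a conjugate $g_{i,\tau}$ of $g_i$ acts on $V(R)$ through $\wedge^{N/2}R(g_i)$ on the factor $\tau$, and trivially on the other factors. The $g_{i,\tau}$ act on $H$.

Let $\mathcal T$ be the ring of invariants of $s$-tuples $(R(g_1),\dots,R(g_s))$ in $\GL_N$. It acts on $H$ through Hecke operators. Let $\mathcal B$ be the $\mathcal T$-algebra generated by the above operators on $V(R)$, for the generic tuple $R$.

\begin{lem}\label{action}
The action of $\mathcal T$ and the $g_{i,\tau}$ makes $H$ a $\mathcal B$-module.
\end{lem}
\begin{proof}
Let $\omega$ be a relation in $\mathcal B$. By (B), $H^d_c$ is right exact in the coefficients, up to a fixed power of $p\Delta$. By (E), the image of $H^d_c\to H^d$ modulo $\varpi^m$ is therefore a quotient of a lattice of cusp forms, up to the same error. We may take these forms supercuspidal at a place above $p$, with weights in general position at all embeddings.

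For such a form, $R$ is irreducible and its monodromy group contains a maximal torus. So either this group is $\GL_N$, or $R$ is induced.

Suppose that it is $\GL_N$. Comparing weights, and using Goursat's lemma, we see that the joint monodromy of the $R^\tau$ contains $\prod_\tau\SL_N$. The representation $V(R)$ is minuscule. By (D) and \cite[\S3]{Ne18}, the cohomology of the form is a sum of copies of $V(R)$. So $\omega$ kills it.

Suppose that $R$ is induced. Then $N!$-th powers are block diagonal, with blocks of size at most $N/2$. They therefore satisfy the standard polynomial identity of degree $N$. This identity fails at $x$, since $\dim\sigma>N/2$. Hence some trace function $\delta$ vanishes on all induced $R$, while $\delta(x)\ne0$.

So $\delta\omega$, times a fixed power of $p\Delta$, kills the map $C_c\to C$. After completion at $x$ this map is a quasi-isomorphism and $p\Delta\delta$ is a unit. Thus $\omega H=0$.
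\end{proof}

Complete $\mathcal T$ at $x$ and diagonalize $R(g_1)$. The indices fall into three sets $I_1,I_2,I_3$, which we number so that they have degrees $1,0,-1$. The weights of $V(R)$ are the families $\mu=(\mu_\tau)$ of subsets of size $N/2$. The eigenvalues of the $g_{1,\tau}$ at $x$ separate these weights. So $H=\bigoplus H_\mu$.

Each eigenprojection of $R(g_i)$ acts on $\wedge^{N/2}R$, as a derivation, by a polynomial in $\wedge^{N/2}R(g_i)$. Hence $\mathcal B$ contains, on each factor $\tau$, the Lie algebra generated by these projections. That Lie algebra contains $R(g_i)$ and the diagonal matrices, and so it contains every $R(g_i)_{jk}E_{jk}$.

The three summands of $x$ are irreducible. After rescaling the basis, the Lie algebra therefore contains $E_{jk}$ whenever $j$ and $k$ lie in the same set. Consequently any entry from the block $I_\alpha\times I_{\alpha'}$ gives a map $H_\mu\to H_{\mu'}$, whenever $\mu'$ arises from $\mu$ by replacing one index of $I_{\alpha'}$ by one of $I_\alpha$. By taking brackets, the same holds for products of entries. These maps compose by multiplying the entries.

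By the choice of the $g_i$, we can pick entries whose linear terms are the coordinates of Proposition \ref{family}(iv). We get $b_1,\dots,b_a$ in $I_1\times I_3$ and $c_1,\dots,c_a$ in $I_3\times I_1$. We also get $w$ in $I_1\times I_2$ and $w'$ in $I_2\times I_3$, both unit multiples of the coordinate of degree $1$.

Let $I$ be the ideal generated by the $b_ic_j$ and the $ww'c_j$. Its zero locus consists of block diagonal representations, and has dimension at most $N|Q|-2a+1$. Since $H$ has flat dimension at most $\beta$, we obtain
\begin{equation}\label{depth}
H^i_I(H)=0\qquad\text{for }i<2a-1.
\end{equation}

\subsection{Conclusion}

Match the indices of $I_1$ with those of $I_3$. A \emph{slot} is a matched pair together with some $\tau\in\Phi$. There are $n_1f=2a$ slots; number them $0,\dots,2a-1$. Fix $N/2-n_1$ indices of $I_2$, to be included in every $\mu_\tau$, and one further index $l\in I_2$.

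For $i\in\{0,1,2\}$ and $0\le j\le2a-1$, define a weight as follows. The slots $1,\dots,j$ contribute their index in $I_1$. The later slots contribute their index in $I_3$. Slot $0$ contributes its index in $I_3$ if $i=0$, the index $l$ if $i=1$, and its index in $I_1$ if $i=2$. Let $H(i,j)$ be the corresponding summand of $H$.

The $b$'s and $ww'$ raise $j$ by one, or carry $i=0$ to $i=2$. The $c$'s make the reverse moves. The entry $w'$ carries $i=0$ to $i=1$, and $w$ carries $i=1$ to $i=2$. Form the following Koszul complexes:
\begin{itemize}
\item on $(b_1,\dots,b_a,w')$, from $H(0,0)$ to $H(1,a)$;
\item on $(b_1,\dots,b_a,w)$, from $H(1,0)$ to $H(2,a)$;
\item on $(c_1,\dots,c_a)$, from $H(i,2a-1)$ to $H(i,a-1)$, for $i=1,2$;
\item on $(c_1,\dots,c_a)$, along $H(2,2a-1),\dots,H(2,a),H(0,a)$.
\end{itemize}
In each complex, every generator of $I$ is the product of one of the Koszul elements with a map in the reverse direction. So it is null-homotopic, and $I$ kills the cohomology. Each complex has length at most $a+1<2a-1$. By \eqref{depth}, all of them are exact.

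Exactness at the right-hand ends gives
\begin{align*}
H(1,a)&=bH(1,a-1)+w'H(0,a),& H(i,a-1)&=cH(i,a)\quad(i=1,2),\\
H(2,a)&=bH(2,a-1)+wH(1,a),& H(0,a)&=cH(2,a),
\end{align*}
where $bH$ means $\sum_jb_jH$, and similarly for $c$. Substituting, we find
$$H(1,a)=IH(1,a)+w'cH(2,a),\qquad\text{and then}\qquad H(2,a)=IH(2,a).$$
The module $H$ is derived complete, so $H(2,a)=0$ by Nakayama's lemma.

Any other weight can be joined to this one, and back, by moves whose entries are non-zero on the branch $z_1=0$. The product of these entries kills the corresponding $H_\mu$. So $H$ is killed by a function that does not vanish on that branch. This contradicts Lemma \ref{nonzero}.

Hence $U$ is automorphic after some base change. By Lemma \ref{descent}, every constituent of $\rho_{\pi,\lambda}$ is automorphic, and $\rho_{\pi,\lambda}$ is irreducible. This proves Theorem \ref{main}. Corollary \ref{maincor} follows from Theorem \ref{known}. \qed

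\end{document}
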